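\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{construction}[thm]{Construction}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setting}[thm]{Setting}
\numberwithin{equation}{section}

\DeclareMathOperator{\MY}{MY}
\DeclareMathOperator{\nmod}{mod}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\supp}{supp}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\sA}{\mathscr A}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
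\newcommand{\sO}{\mathscr O}
\newcommand{\sQ}{\mathscr Q}
\newcommand{\sS}{\mathscr S}
\newcommand{\sT}{\mathscr T}
\newcommand{\what}{\widehat}

\title[The Miyaoka-Yau inequality and the number of moduli]{The Miyaoka-Yau
inequality and the number of moduli of canonical models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a projective klt variety of general type with nef canonical divisor, we
show that the left side of the Miyaoka-Yau inequality is at least a positive
constant times the number of moduli of the canonical model. The constant depends
only on the dimension, and the linear order of the bound is optimal. The result
extends to dlt pairs with standard coefficients. We also prove corresponding
bounds for spaces of infinitesimal deformations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

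The Chern classes of an $n$-dimensional complex projective manifold $X$ with
ample canonical divisor satisfy the \emph{Miyaoka-Yau inequality},
\cite{Miy77,Yau77},
\[
  \bigl(2(n+1)\cdot c_2(\sT_X)-n\cdot c_1(\sT_X)^2\bigr)\cdot[K_X]^{n-2}\ge0 .
\]
Equality characterises quotients of the unit ball. By a theorem of Calabi and
Vesentini, these have no deformations if $n\ge2$, \cite{CV60}. The inequality is
therefore strict as soon as $X$ moves in a non-trivial family.

Greb, Kebekus, Peternell and Taji carried the inequality over to the singular
varieties of the Minimal Model Program. If $X$ is projective and klt, and if
$K_X$ is big and nef, they use $\bQ$-Chern classes to form the rational number
\[
  \MY(X):=\bigl(2(n+1)\cdot\what c_2(\sT_X)-n\cdot\what c_1(\sT_X)^2\bigr)
  \cdot[K_X]^{n-2},
\]
and prove that $\MY(X)\ge0$, \cite[Thm.~1.1]{GKPT19}. We show that every
parameter on which $X$ depends contributes a definite amount to this number.

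\subsection{Main results of this paper}

The \emph{number of moduli} $\nmod(X)$ is the smallest transcendence degree over
$\bQ$ of a field over which the canonical model $X_{can}$ can be defined. It
counts the algebraically independent parameters that are needed to write down
$X_{can}$.

\begin{thm}[Miyaoka-Yau inequality with moduli term]\label{thm:main}
  For every $n\ge2$ there exists a number $\varepsilon_n>0$ with the following
  property. If $X$ is any projective klt variety of dimension $n$ with $K_X$ big
  and nef, then
  \[
    \bigl(2(n+1)\cdot\what c_2(\sT_X)-n\cdot\what c_1(\sT_X)^2\bigr)
    \cdot[K_X]^{n-2}\ \ge\ \varepsilon_n\cdot\nmod(X).
  \]
\end{thm}

The assumptions are those of \cite[Thm.~1.1]{GKPT19}. The number $\varepsilon_n$
depends neither on the volume $[K_X]^n$, nor on the Cartier index of $K_X$. In
particular, $X_{can}$ is defined over a number field whenever
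$\MY(X)<\varepsilon_n$. In terms of families, the result reads as follows.

\begin{cor}[Dimension of families of canonical models]\label{cor:families}
  Let $(X_s)_{s\in S}$ be a flat, projective family of $n$-dimensional klt
  varieties with ample canonical divisor over a variety $S$, where $n\ge2$.
  Assume that every isomorphism class occurs at most countably often. Then
  $\varepsilon_n\cdot\dim S\le\MY(X_s)$ for very general $s\in S$.
\end{cor}

Theorem~\ref{thm:main} is the special case $\Delta=0$ of a statement for pairs.
Section~\ref{sec:notation} defines the invariants $\MY(X,\Delta)$ and
$\nmod(X,\Delta)$.

\begin{thm}[The case of pairs]\label{thm:pairs}
  For every $n\ge2$ there exists a number $\varepsilon_n>0$ such that
  \[
    \MY(X,\Delta)\ \ge\ \varepsilon_n\cdot\nmod(X,\Delta)
  \]
  for every $n$-dimensional projective dlt pair $(X,\Delta)$ with coefficients
  in $\{1-\frac1a\mid a\in\mathbb N^+\}\cup\{1\}$ and with $K_X+\Delta$ big and
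  semiample.
\end{thm}

By way of dlt modifications, this applies to all log canonical pairs with these
coefficients and with ample log canonical divisor.

Moduli spaces can be highly non-reduced, so that a bound for their dimension does
not control their tangent spaces. These are bounded by the next result, at the
price of fixing the index.

\begin{thm}[Infinitesimal deformations, I]\label{thm:inf}
  For all $n\ge2$ and $r\ge1$ there exists a number $\varepsilon_{n,r}>0$ with
  the following property. Let $X$ be a projective klt variety of dimension $n$
  such that $rK_X$ is Cartier and ample. Then
  \[
    \MY(X)\ \ge\ \varepsilon_{n,r}\cdot h^1(U,\sT_X)
  \]
  for $U=X$, and more generally for every open set $U\subseteq X$ whose
  complement has codimension at least three.
\end{thm}

For manifolds, Theorem~\ref{thm:inf} is a single inequality that contains both
the Miyaoka-Yau inequality and the infinitesimal rigidity of ball quotients. For
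surfaces near the Miyaoka-Yau line, the method gives a small explicit constant.

\begin{thm}[Infinitesimal deformations, II]\label{thm:surfaces}
  If $X$ is a smooth minimal surface of general type with
  $c_1^2>\frac83\cdot c_2$, then
  $h^1(X,\sT_X)\le\frac47\cdot(3c_2-c_1^2)$.
\end{thm}

The linear order of all these bounds is optimal, see
Section~\ref{sec:examples}. We do not determine the optimal constants.

\subsection{Outline of the proof}

Deformations of $X$ give an extension of the cotangent sheaf by a trivial sheaf.
If $\MY(X)$ is small compared to the volume, the Bogomolov-Gieseker inequality
for Higgs sheaves forces this extension to split outside a divisor of degree at
most $\MY(X)$. We apply this to the sheaf of differentials over $\bQ$. The result
is that all derivations of $\bC$ lift to derivations of the function field of
$X$, with poles bounded by one divisor $D$ whose degree is linear in $\MY(X)$.

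It remains to count the moduli that $D$ can carry. The difficulty is that on a
singular variety, the components of $D$ may have arbitrarily small degree. We
avoid restricting to them, and consider instead the chain of spaces
$W_j=H^0(X,mK_X+jD)$. The lifted derivations map $W_j$ to $W_{j+1}$. A volume
estimate and the pigeonhole principle give one index $j$ for which
$\dim W_{j+1}/W_j$ is bounded linearly by $\MY(X)$. Up to a comparable number of
linear conditions, derivations can then be chosen to annihilate $n+2$ general
forms in $W_j$. This makes a birational model of $X$ constant.

Since klt canonical models may well be rational varieties, this is not yet
enough. The last ingredient is a descent theorem. It says that the field of
definition of $X_{can}$ is determined by a birational model together with the
poles of the $m$-canonical forms, for a number $m$ that depends only on $n$.

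\subsection{Structure of the paper}

Section~\ref{sec:notation} fixes notation and states the results that we quote.
Sections~\ref{sec:ext}--\ref{sec:descent} prove the splitting result, lift
derivations, and establish the descent theorem. Theorems~\ref{thm:main} and
\ref{thm:pairs} and Corollary~\ref{cor:families} are shown in
Section~\ref{sec:proof}, and Theorems~\ref{thm:inf} and \ref{thm:surfaces} in
Section~\ref{sec:inf}. Section~\ref{sec:examples} discusses examples and
remaining questions.

\subsection{Earlier work}

The inequality of \cite{GKPT19} has been extended to pairs by Guenancia and Taji
\cite{GT22}, to varieties with big canonical divisor by Iwai, Jinnouchi and Zhang
\cite{IJZ25}, and has been refined for intermediate Kodaira dimension by M\"uller
\cite{Mul26}. The case of equality is studied in \cite{GKPT20,CGG24,ZZZ26}. The
inequalities in these papers do not involve deformations.

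For smooth surfaces, Catanese bounded the number of moduli by
$10\chi(\sO_X)+3c_1^2+108$, \cite{Cat84}. This bound grows with the volume, even
along the Miyaoka-Yau line. The closest predecessor of our results is due to
Reider \cite{Rei05}, who proved that $h^1(X,\sT_X)\le9\cdot(3c_2-c_1^2)$ for
smooth surfaces with ample canonical divisor and $c_1^2\ge\frac83c_2$. The idea
of studying the instability of the universal extension of $\Omega^1_X$ is his.
For $c_1^2>\frac83c_2$, Theorem~\ref{thm:surfaces} improves his constant and
removes the ampleness assumption. We are not aware of earlier bounds of this kind
in dimension three or more, even for manifolds.

Several other ideas are borrowed. The Higgs sheaves of Section~\ref{sec:ext} are
variants of those used by Simpson \cite{Sim88} and in \cite{GKPT19}. Estimating
Chern classes along a Harder-Narasimhan filtration goes back to Miyaoka
\cite{Miy87}. Descent to the constants of a derivation is a standard tool of
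differential algebra, see Buium \cite{Bui86}. The use of adjoint linear systems
and of toroidal divisors in Section~\ref{sec:descent} is inspired by Hacon,
McKernan and Xu \cite{HMX13}.

\section{Notation and standard facts}\label{sec:notation}

\subsection{Global conventions}

Varieties are irreducible and, unless we say otherwise, defined over $\bC$. We
use the terminology of \cite{KM98} for singularities of pairs. The log
discrepancy of a prime divisor $E$ over $X$ is denoted by $A_{X,\Delta}(E)$. If
it vanishes, $E$ is called an \emph{lc place}. The coefficient of a prime divisor
$P$ in a divisor $D$ is denoted by $\ord_PD$.

\begin{setting}\label{set:main}
  In Sections~\ref{sec:notation}--\ref{sec:proof}, the pair $(X,\Delta)$ is as in
  Theorem~\ref{thm:pairs}. We write $L:=K_X+\Delta$ and $v:=[L]^n>0$. The
  \emph{degree} of a $\bQ$-Weil divisor $D$ is $\deg D:=D\cdot[L]^{n-1}$. The
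  ample model of the pair is denoted by $(X_{can},\Delta_{can})$.
\end{setting}

\subsection{Pluricanonical forms}

A \emph{form of weight $i$} is an element of
$(\bigwedge^n\Omega^1_{\bC(X)/\bC})^{\otimes i}$. It has a well-defined order
along every prime divisor over $X$. Given a $\bQ$-Weil divisor $D$, we write
$H^0(iL+D)$ for the space of forms $s$ of weight $i$ that satisfy
$\ord_Ps\ge-\ord_P(i\Delta+D)$ for all prime divisors $P\subset X$. Set
$R_i:=H^0(iL)$. Pulling back the effective $\bQ$-Cartier divisor
$\operatorname{div}(s)+i\Delta$, we find that
\begin{equation}\label{eq:ord}
  \ord_Es\ge i\cdot\bigl(A_{X,\Delta}(E)-1\bigr)
  \quad\text{for all $s\in R_i$ and all $E$ over $X$.}
\end{equation}
The same holds for any other pair.

\begin{fact}[{Effective birationality, \cite[Thm.~1.3]{HMX14}}]\label{fact:HMX}
  There exists a number $\ell\in\mathbb N^+$, depending only on $n$, such that
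  $R_\ell$ defines a birational map for every pair as in Setting~\ref{set:main}.
\end{fact}

We fix $\ell$, and set
\begin{equation}\label{eq:constants}
  m:=\ell\cdot(n\ell+1)\quad\text{and}\quad b:=4n\ell+2 .
\end{equation}

\begin{lem}[Sections and degree]\label{lem:h0}
  Let $M$ be a Weil divisor on $X$ such that $|M|$ defines a birational map. Then
  both $h^0(X,M)-n$ and $\vol(M)$ are at most $(\deg M)^n/v^{n-1}$.
\end{lem}
\begin{proof}
  Let $\pi$ be a resolution on which the moving part $|H|$ of $|M|$ is basepoint
  free. Then $H\cdot[\pi^*L]^{n-1}\le\deg M$, so that
  $[H]^n\le(\deg M)^n/v^{n-1}$ by the Khovanskii-Teissier inequality. The image
  of $X$ is a non-degenerate variety of degree $[H]^n$, which gives
  $h^0(X,M)\le[H]^n+n$. For the volume, apply the bound for $[H]^n$ to the
  multiples of $M$ and use Fujita approximation.
\end{proof}

\subsection{Fields of definition}

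\begin{lem}[Field of moduli]\label{lem:kX}
  Among the algebraically closed subfields of $\bC$ over which
  $(X_{can},\Delta_{can})$ can be defined, there is a smallest one. We denote it
  by $k_X$.
\end{lem}
\begin{proof}
  For sufficiently divisible $i$, the bases of $R_i$ embed $X_{can}$ into
  projective space. The images of $X_{can}$ and $i\Delta_{can}$ form one orbit of
  the projective linear group in a product of Chow varieties. The pair can be
  defined over an algebraically closed field $k$ if and only if the orbit has a
  $k$-point. This happens if and only if the closure of the orbit is defined over
  $k$. A closed subvariety has a smallest field of definition, and we take its
  algebraic closure.
\end{proof}

We set $\nmod(X,\Delta):=\operatorname{trdeg}_\bQ k_X$. The following two facts
will be used repeatedly. Let $k\subseteq\bC$ be algebraically closed, and let $Z$
be a smooth projective variety that is defined over $k$.

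\begin{fact}[Lc places are defined over $k$]\label{fact:places}
  If $B\subset Z$ is a reduced snc divisor defined over $k$, then all log
  discrepancies of $(Z,B)$ are non-negative integers. Every lc place is obtained
  by repeatedly blowing up strata, cf.\ \cite[Lem.~2.29 and 2.45]{KM98}, and is
  hence defined over $k$.
\end{fact}

\begin{fact}[Orders of linear combinations]\label{fact:min}
  Let $E$ be a prime divisor over $Z$, and let $w_1,\dots,w_p$ be forms of the
  same weight, all defined over $k$. If $\lambda_1,\dots,\lambda_p\in\bC$ are
  linearly independent over $k$, then
  $\ord_E(\sum\lambda_iw_i)=\min\ord_Ew_i$.
\end{fact}

Fact~\ref{fact:min} holds because $k(E)$ and $\bC$ are linearly disjoint over
$k$, so that leading terms cannot cancel.

\subsection{The orbifold cotangent sheaf}\label{ssec:orb}

There is an open set $X^\circ\subseteq X$, with complement of codimension at
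least three, that is covered by the images of finitely many \emph{charts}. These
are quasi-finite morphisms $p_i:U_i\to X$, where $U_i$ is smooth and
$p_i^*(K_X+\Delta)=K_{U_i}+B_i$ for a reduced snc divisor $B_i$. We refer to
\cite[Sect.~3]{GKPT19} and \cite{GT22}. In brief, a local index-one cover of
$K_X+\Delta$ makes the boundary reduced. In codimension two, the cover is snc
along its boundary and has quotient singularities elsewhere.

\begin{construction}[Orbifold cotangent sheaf]\label{cons:orb}
  Let $\gamma:\what X\to X$ be the normalisation of $X$ in a finite Galois
  extension of $\bC(X)$ that contains all $\bC(U_i)$, and let $G$ be the Galois
  group. Let $\what P\subset\what X$ be a prime divisor with image $P$, let $z$
  be a local equation of $P$ and $c:=\ord_P\Delta$. We write $z^c$ for any
  function whose order along $\what P$ is $c$ times that of $z$. Define
  $\what\Omega$ as the reflexive $G$-sheaf of rational $1$-forms that is
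  generated, at the generic point of each $\what P$, by $\gamma^*\Omega^1_X$ and
  $z^{-c}dz$.

  By Zariski's main theorem, every point of
  $\what X^\circ:=\gamma^{-1}(X^\circ)$ has a $G$-translate near which $\gamma$
  factors through a chart. There, $\what\Omega$ is the pull-back of
  $\Omega^1_{U_i}(\log B_i)$, because the two sheaves agree in codimension one.
  Thus $\what\Omega$ is locally free on $\what X^\circ$. Its determinant is
  $\bQ$-linearly equivalent to $\gamma^*L$.
\end{construction}

Choose a projective resolution $Y\to\what X$, with induced map $g:Y\to X$, such
that $B_Y:=g^{-1}(\lfloor\Delta\rfloor)$ is an snc divisor. Set
$Y^\circ:=g^{-1}(X^\circ)$. For a coherent sheaf $\sG$ and a class $\beta$ of
codimension two on $Y$, we write
\[
  \deg\sG:=\tfrac1{|G|}\cdot c_1(\sG)\cdot[g^*L]^{n-1}
  \quad\text{and}\quad
  \langle\beta\rangle:=\tfrac1{|G|}\cdot\beta\cdot[g^*L]^{n-2}.
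\]
Slopes $\mu$ and stability refer to this degree. By the projection formula, both
numbers depend only on restrictions to $Y^\circ$. They are therefore defined for
locally free sheaves on $\what X^\circ$ and their Chern classes. For
$\what\Omega$, this is the usual definition of the orbifold Chern numbers of
$(X,\Delta)$. We have $\deg\what\Omega=\langle c_1(\what\Omega)^2\rangle=v$, and
we set
\begin{equation}\label{eq:MY}
  \MY(X,\Delta):=\bigl\langle2(n+1)\cdot c_2(\what\Omega)
  -n\cdot c_1(\what\Omega)^2\bigr\rangle
  =v-2(n+1)\cdot\langle\ch_2(\what\Omega)\rangle .
\end{equation}
We often write $\MY$ for this number.

\begin{fact}[{Semistability, \cite{GT22}}]\label{fact:ss}
  The sheaf $\what\Omega$ is semistable with respect to $\gamma^*L$.
\end{fact}

For $\Delta=0$, this is \cite[Thm.~7.1]{GKPT19}, which rests on \cite{Gue16}.
Semistability and $G$-semistability agree, because the maximal destabilising
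subsheaf is unique.

\begin{fact}[Bogomolov-Gieseker inequality]\label{fact:BG}
  Let $\sG$ be a torsion free sheaf on $Y$ with a Higgs field
  $\theta:\sG\to\sG\otimes\Omega^1_Y(\log B_Y)$, possibly zero. If $(\sG,\theta)$
  is stable, then
  \[
    2\cdot\langle\ch_2(\sG)\rangle\ \le\
    \frac{\langle c_1(\sG)^2\rangle}{\rank\sG}\ \le\
    \frac{\mu(\sG)\cdot\deg\sG}{v}.
  \]
\end{fact}

For ample polarisations, the first inequality is due to Simpson \cite{Sim88} and,
in the logarithmic case, to Mochizuki \cite{Moc06}; see also \cite{Lan15}. It
extends to the nef class $g^*L$ by openness of stability,
\cite[Sect.~4.3]{GKPT19}. The second inequality is the Hodge index theorem.

\part{Foundational material}

\section{Extensions of the cotangent sheaf}\label{sec:ext}

Consider an exact sequence of locally free $G$-sheaves on $\what X^\circ$,
\begin{equation}\label{eq:ext}
  0\to\sO^{\oplus t}\to\what\sA\to\what\Omega\to0 .
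\end{equation}

\begin{defn}[Rational splitting]
  A \emph{rational splitting} of \eqref{eq:ext} is a saturated $G$-subsheaf
  $\what\sF\subseteq\what\sA$ of rank $n$ that injects into $\what\Omega$. The
  determinant of $\what\sF\to\what\Omega$ vanishes along a $G$-invariant divisor,
  which we write as $\gamma^*D_0$. The effective $\bQ$-divisor $D_0$ on $X$ is
  the \emph{divisor of the splitting}.
\end{defn}

Observe that $\deg D_0=v-\deg\what\sF$. By Cramer's rule, the rational section
$\what\Omega\dashrightarrow\what\sA$ and the rational projection
$\what\sA\dashrightarrow\sO^{\oplus t}$ defined by $\what\sF$ have poles bounded
by $\gamma^*D_0$.

\begin{prop}[Splitting near equality]\label{prop:split}
  If $\MY<v/n^2$, then every sequence \eqref{eq:ext} has a rational splitting
  whose divisor satisfies $\deg D_0\le\MY$.
\end{prop}
\begin{proof}
  \emph{Step 1: Setup.} Pull $\what\sA$ back to $Y^\circ$, where it maps to
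  $\Omega^1_Y(\log B_Y)$, and extend it to a torsion free sheaf $\sE$ on $Y$.
  Replacing $\sE$ by a subsheaf that agrees with it on $Y^\circ$, we may assume
  that the map extends to a morphism $\iota:\sE\to\Omega^1_Y(\log B_Y)$. We have
  $\deg\sE=v$ and $\langle\ch_2(\sE)\rangle=\langle\ch_2(\what\Omega)\rangle$.
  Since $\ker\iota$ is trivial on $Y^\circ$, its subsheaves have non-positive
  degree. Together with Fact~\ref{fact:ss}, this shows that
  \begin{equation}\label{eq:degF}
    \deg\sF\le\frac{\rank\iota(\sF)}{n}\cdot v
    \quad\text{for every subsheaf }\sF\subseteq\sE .
  \end{equation}
  As degrees form a discrete set, the maximum
  \[
    \nu:=\max_{\sF\subseteq\sE}\ \frac{\deg\sF}{\rank\sF+1}
  \]
  exists. It is positive. Call a subsheaf \emph{extremal} if it attains the
  maximum. Saturations of extremal subsheaves are extremal. Fix a saturated
  extremal subsheaf $\sF$ of minimal rank.

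  \smallskip
  \emph{Step 2: A stable Higgs sheaf.} Equip $\sF\oplus\sO_Y$ with the Higgs
  field $\theta(x,y):=(0,1)\otimes\iota(x)$. Its slope is $\nu$, and we claim
  that it is stable. Let $\sG\ne0$ be a saturated, invariant subsheaf of smaller
  rank. If $\theta|_\sG=0$, then $\sG\subseteq\ker\iota\oplus\sO_Y$, and
  $\mu(\sG)\le0$. Otherwise, invariance implies that $\sG$ contains the summand
  $\sO_Y$. Then $\sG=\sF'\oplus\sO_Y$ with $\rank\sF'<\rank\sF$, and
  $\mu(\sG)<\nu$ by the choice of $\sF$.

  \smallskip
  \emph{Step 3: Chern classes.} By maximality of $\nu$, every non-zero subsheaf
  of $\sE/\sF$ has slope at most $\nu$. By \eqref{eq:degF}, every quotient of
  $\sE$ has non-negative degree. Refining the Harder-Narasimhan filtration, we
  thus obtain a filtration of $\sE/\sF$ whose quotients are torsion free and
  stable, with slopes in $[0,\nu]$. Apply Fact~\ref{fact:BG} to these quotients
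  and to $\sF\oplus\sO_Y$. Their degrees are non-negative and add up to $v$, so
  that $2\cdot\langle\ch_2(\sE)\rangle\le\nu$. By \eqref{eq:MY},
  \begin{equation}\label{eq:nu}
    \MY\ge v-(n+1)\cdot\nu .
  \end{equation}

  \smallskip
  \emph{Step 4: End of proof.} The assumption and \eqref{eq:nu} give
  $\nu>\frac{n-1}{n^2}\cdot v$. Let $\sF'$ be any extremal subsheaf and set
  $\rho:=\rank\iota(\sF')$. If $\rho<n$, then \eqref{eq:degF} yields
  $\nu\le\frac{\rho}{n(\rho+1)}\cdot v\le\frac{n-1}{n^2}\cdot v$. If
  $\rank\sF'>n$, it yields $\nu\le\frac{v}{n+2}\le\frac{n-1}{n^2}\cdot v$. Both
  are absurd. Every extremal subsheaf therefore has rank $n$, and $\iota$ is
  injective on it.

  The function $\phi(\sG):=\deg\sG-\nu\cdot(\rank\sG+1)$ is non-positive on all
  subsheaves of $\sE$, and
  \[
    \phi(\sF+\sF')+\phi(\sF\cap\sF')=\phi(\sF)+\phi(\sF')=0 .
  \]
  It follows that $\sF+\sF'$ is extremal, and hence of rank $n$. So $\sF$ is the
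  only saturated extremal subsheaf. Saturated subsheaves of $\sE$ correspond to
  saturated subsheaves of $\what\sA$ of the same degree, because divisors
  contracted by $g$ have degree zero. The subsheaf $\what\sF$ that corresponds to
  $\sF$ is thus $G$-invariant, and is a rational splitting. By \eqref{eq:nu}, its
  divisor has degree $v-(n+1)\cdot\nu\le\MY$.
\end{proof}

\begin{rem}[The smooth case]\label{rem:smooth}
  If $X$ is smooth and $\Delta=0$, we can take $Y=\what X=X^\circ=X$. By Step~2
  and Fact~\ref{fact:BG}, the splitting $\sF$ then satisfies
  $2(n+1)\cdot\langle\ch_2(\sF)\rangle\le\langle(K_X-D_0)^2\rangle$.
\end{rem}

\section{Connections}\label{sec:conn}

\subsection{Definitions and elementary properties}

Let $\Der(\bC)$ be the complex vector space of all derivations of the field
$\bC$. By a \emph{model} of $X$, we mean a variety $X_0$ over an algebraically
closed field $\kappa\subset\bC$ of finite transcendence degree, together with an
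identification $X=X_0\otimes_\kappa\bC$.

\begin{defn}[Connection]\label{def:conn}
  A \emph{connection} on $X$ is a $\bC$-linear map that assigns to every
  $\delta\in\Der(\bC)$ a derivation $\nabla_\delta$ of $\bC(X)$ extending
  $\delta$, such that for some model $X_0/\kappa$, the restriction of
  $\nabla_\delta$ to $\kappa(X_0)$ depends only on $\delta|_\kappa$.

  Let $D$ be an effective $\bQ$-divisor. The connection has \emph{poles bounded
  by $D$} if for all $\delta$ and all prime divisors $P\subset X$, with local
  equation $z$, we have
  \begin{align*}
    \ord_P(\nabla_\delta f)&\ge-\ord_PD&&\text{for all }f\in\sO_{X,P},\\
    \ord_P(\nabla_\delta z/z)&\ge-\ord_PD&&\text{if }P\subseteq\supp(\Delta+D).
  \end{align*}
\end{defn}

The condition on the model remains true when $\kappa$ is enlarged. Since
$\nabla_\delta$ preserves $\bC$, it acts on $\Omega^1_{\bC(X)/\bC}$ by
$\nabla_\delta(f\,dh)=\nabla_\delta(f)\,dh+f\,d(\nabla_\delta h)$. It therefore
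acts on forms of any weight.

\begin{lem}[Derivatives of forms]\label{lem:Lie}
  If $\nabla$ has poles bounded by $D$, then $\nabla_\delta$ maps $H^0(iL+jD)$ to
  $H^0(iL+(j+1)D)$, for all $i$ and $j$.
\end{lem}
\begin{proof}
  Let $P\subset X$ be a prime divisor. If $P\not\subseteq\supp(\Delta+D)$, then
  $\nabla_\delta$ preserves $\sO_{X,P}$, and hence the forms that are regular
  along $P$. Otherwise, choose \'etale coordinates $z,z_2,\dots,z_n$ at the
  generic point of $P=\{z=0\}$, and write a given form as
  $s=u\,z^e\,(\frac{dz}{z}\wedge dz_2\wedge\dots\wedge dz_n)^{\otimes i}$, where
  $u$ is a unit. Then
  \[
    \frac{\nabla_\delta s}{s}=\frac{\nabla_\delta u}{u}
    +e\cdot\frac{\nabla_\delta z}{z}
    +i\cdot\Bigl(z\frac{\partial}{\partial z}\Bigl(\frac{\nabla_\delta z}{z}\Bigr)
    +\sum_{a\ge2}\frac{\partial}{\partial z_a}(\nabla_\delta z_a)\Bigr).
  \]
  The operators $z\,\partial/\partial z$ and $\partial/\partial z_a$ do not
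  decrease the order along $P$. Every term thus has order at least $-\ord_PD$.
\end{proof}

\subsection{Connections with few poles}

\begin{prop}[Existence of connections]\label{prop:conn}
  There exists a connection on $X$ with poles bounded by a $\bQ$-divisor $D$ of
  degree $\deg D\le b\cdot\min\{v,\ n^2\cdot\MY\}$.
\end{prop}
\begin{proof}
  \emph{Step 1: Differentials over $\bQ$.} Choose a model $X_0/\kappa$ such that
  $\Delta$ and the charts of Section~\ref{ssec:orb} are defined over $\kappa$.
  The vector space $N:=\Omega^1_{\kappa/\bQ}\otimes_\kappa\bC$ has finite
  dimension. Let $\sA$ be the pull-back of $\Omega^1_{X_0/\bQ}$ to $X$, and let
  $d_0$ denote the differential over $\bQ$. On the smooth locus of $X$, we have
  an exact sequence
  \[
    0\to N\otimes\sO_X\to\sA\to\Omega^1_X\to0 .
  \]
  Define $\what\sA$ as in Construction~\ref{cons:orb}: in codimension one, it is
  generated by $\gamma^*\sA$ and, over the components of $\Delta$, by
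  $z^{-c}d_0z$, where $z$ is defined over $\kappa$. Where $\gamma$ factors
  through a chart, $\what\sA$ is the pull-back of the sheaf of logarithmic
  differentials over $\bQ$ of the $\kappa$-model of $(U_i,B_i)$. Since that model
  is an snc pair over $\kappa$, we obtain an exact sequence of locally free
  $G$-sheaves on $\what X^\circ$,
  \begin{equation}\label{eq:abs}
    0\to N\otimes\sO\to\what\sA\to\what\Omega\to0 .
  \end{equation}

  \smallskip
  \emph{Step 2: Choice of a splitting.} We claim that \eqref{eq:abs} has a
  rational splitting with
  \[
    \deg D_0\le(2n\ell+1)\cdot\min\{v,\ n^2\cdot\MY\}.
  \]
  If $\MY<v/n^2$, this follows from Proposition~\ref{prop:split}. Otherwise,
  choose $s_0,\dots,s_n\in R_\ell$, defined over $\kappa$, such that the
  functions $f_i:=s_i/s_0$ form a transcendence basis of $\bC(X)$. Their poles
  are bounded by $M:=\operatorname{div}(s_0)+\ell\Delta$, which has degree
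  $\ell v$. The poles of the sections $d_0f_1,\dots,d_0f_n$ of $\what\sA$ are
  hence bounded by $2\gamma^*M$. The saturated subsheaf that they span is a
  rational splitting of degree at least $-2n\ell v$, so that
  $\deg D_0\le(2n\ell+1)\cdot v$.

  \smallskip
  \emph{Step 3: The connection.} Being $G$-invariant, the splitting defines a
  rational projection $q:\sA\dashrightarrow N\otimes\sO_X$. Any
  $\delta\in\Der(\bC)$ gives a linear form on $N$, which depends only on
  $\delta|_\kappa$. Set $\nabla_\delta f:=\delta(q(d_0f))$ for
  $f\in\kappa(X_0)$. This is a derivation with values in $\bC(X)$ that agrees
  with $\delta$ on $\kappa$. Together with $\delta$, it defines a derivation of
  $\bC(X)$, which is the fraction field of $\kappa(X_0)\otimes_\kappa\bC$.

  We check that the poles of this connection are bounded by $D:=2D_0$. Let $P$ be
  a prime divisor with local equation $z$, and set $a:=\ord_PD_0$ and
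  $c:=\ord_P\Delta$. The poles of $q$ on $\what\sA$ are bounded by
  $\gamma^*D_0$. With the Leibniz rule, this gives
  \[
    \ord_P(\nabla_\delta f)\ge-a\quad\text{for all }f\in\sO_{X,P},
    \qquad\text{and}\qquad\ord_P(\nabla_\delta z/z)\ge c-1-a .
  \]
  It remains to see that $\ord_P(\nabla_\delta z/z)\ge-2a$ if $c>0$ or $a>0$.
  If $c=0$, then $\what\sA$, $\what\Omega$ and the splitting are pulled back from
  $X$ at the generic point of $P$. So $a$ is a positive integer, and
  $-1-a\ge-2a$. If $c>0$, then $c\ge\frac12$. For $a\ge\frac12$ we get
  $c-1-a\ge-2a$. For $a<\frac12$, the order is an integer larger than $-1$, and
  is hence non-negative.
\end{proof}

\section{Descent of canonical models}\label{sec:descent}

The point of the following proposition is that it involves only forms of the
bounded weight $m$ that was fixed in \eqref{eq:constants}.

\begin{prop}[Descent]\label{prop:descent}
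  Let $k\subseteq\bC$ be algebraically closed, and let $U$ be a smooth
  quasi-projective variety that is defined over $k$ and birational to $X$. If all
  forms in $R_m$ are regular on $U$, then $k_X\subseteq k$.
\end{prop}
\begin{proof}
  The words ``defined over $k$'' refer to the structure given by $U$. We are free
  to replace $U$ by a dense open subset that is defined over $k$.

  \smallskip
  \emph{Step 1: If all forms in $R_i$ are regular on $U$, then the space $R_i$ is
  defined over $k$.} Write $U=Z\setminus B$, where $(Z,B)$ is a projective snc
  pair over $k$ and $B$ is reduced. Since $(X,\Delta)$ is log canonical,
  \eqref{eq:ord} shows that $R_i\subseteq V_i:=H^0(Z,i(K_Z+B))$. Applied to
  $(Z,B)$, the same inequality shows that the forms in $V_i$ are regular along
  every prime divisor over $Z$ that is not an lc place of $(Z,B)$. Consequently,
  $R_i$ is cut out in $V_i$ by the conditions $\ord_Ps\ge-i\cdot\ord_P\Delta$,
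  where $P$ runs through those prime divisors of $X$ that are lc places of
  $(Z,B)$. By Facts~\ref{fact:places} and \ref{fact:min}, each of these
  conditions describes a subspace defined over $k$.

  \smallskip
  \emph{Step 2: Shrinking $U$.} Both $\ell$ and $n\ell+1$ divide $m$. Taking
  powers, we see that all forms in $R_\ell$ and in $R_{n\ell+1}$ are regular on
  $U$. By Step~1, the space $R_\ell$ is defined over $k$. Using
  Fact~\ref{fact:HMX}, we may shrink $U$ and assume that $R_\ell$ generates
  $\sO_U(\ell K_U)$ and defines an embedding of $U$.

  \smallskip
  \emph{Step 3: Every prime divisor $E\subset U$ is a divisor on $X$, and is not
  a component of $\Delta$.} Choose a smooth projective variety $X'$ that maps
  birationally to $X$, on which $E$ appears as a smooth divisor, and on which
  $R_\ell$ generates an invertible sheaf $\sO_{X'}(H)$ of forms. Then $H$ is
  basepoint free and big. By Step~2, the restriction $H|_E$ is big, and
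  $\sO_{X'}(H)$ equals $\sO_{X'}(\ell K_{X'})$ at the generic point of $E$. By
  Kawamata-Viehweg vanishing, the restriction map
  \[
    H^0(X',K_{X'}+E+nH)\to H^0(E,K_E+nH|_E)
  \]
  is surjective. Its target is not zero. Indeed, the same vanishing theorem shows
  that for $j\ge1$, the number $h^0(E,K_E+jH|_E)$ is given by a polynomial of
  degree $n-1$. It is positive for some $j\le n$, and then also for $j=n$.

  We obtain a form $s$ of weight $n\ell+1$ with $\ord_Es=-1$, and with
  $\ord_Ps\ge-n\ell\cdot\ord_P\Delta$ for all prime divisors $P\ne E$ of $X$. If
  $E$ were exceptional over $X$, then $s$ would lie in $R_{n\ell+1}$. The same
  would hold if $E$ were a component of $\Delta$, because its coefficient is then
  at least $\frac12$. This is impossible, as the forms in $R_{n\ell+1}$ are
  regular on $U$.

  \smallskip
  \emph{Step 4: End of proof.} By Step~3, the forms in $R_i$ are regular on $U$
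  for every $i$. By Step~1, all $R_i$ are defined over $k$. For sufficiently
  divisible $i$, the variety $X_{can}$ is the closure of the image of $U$ under
  the map given by $R_i$. The coefficient of a prime divisor in $i\Delta_{can}$
  is the largest pole order along it of a form in $R_i$. Hence both $X_{can}$ and
  $\Delta_{can}$ are defined over $k$.
\end{proof}

\part{The Miyaoka-Yau inequality with moduli term}

\section{The number of moduli}\label{sec:proof}

\subsection{Proof of Theorem~\ref*{thm:pairs}}

With the constants of \eqref{eq:constants}, we will show that
\begin{equation}\label{eq:explicit}
  \nmod(X,\Delta)\le n^2(n+2)\cdot b\cdot(m+b+1)^n\cdot\MY(X,\Delta).
\end{equation}

\subsubsection*{Step 1: Choice of a linear system}

Let $\nabla$ and $D$ be as in Proposition~\ref{prop:conn}, and set $d:=\deg D$.
Consider the increasing chain of spaces $W_j:=H^0(mL+jD)$, for $j\ge0$. They
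contain $R_m$ and hence define birational maps. By Lemma~\ref{lem:h0},
\[
  n<\dim W_j\le n+(m+jd/v)^n\cdot v .
\]
We claim that there exists an index $j$ with
\begin{equation}\label{eq:pigeon}
  e:=\dim W_{j+1}/W_j\le(m+b+1)^n\cdot d .
\end{equation}
If $d=0$, the dimensions are bounded and the claim is clear. Otherwise, set
$J:=\lceil v/d\rceil$. Then $Jd\le v+d\le(b+1)\cdot v$, and so
$\dim W_J/W_0\le(m+b+1)^n\cdot v$. Since $v/J\le d$, one of the first $J$ steps
of the chain satisfies \eqref{eq:pigeon}. Fix such an index $j$.

\subsubsection*{Step 2: Choice of general forms}

Choose a basis $w_1,\dots,w_p$ of $W_j$ and a log resolution $X'\to X$ of the
pair. Let $B'\subset X'$ be the reduced sum of the exceptional divisors and of
the strict transform of $\Delta$. Take a model $X_0/\kappa$ as in
Definition~\ref{def:conn}, with $\kappa$ so large that $\Delta$ and all these
data are defined over $\kappa$. In particular, $k_X\subseteq\kappa$. Pick complex
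numbers $\lambda_{ai}$ that are algebraically independent over $\kappa$, and set
\[
  s_a:=\sum\nolimits_i\lambda_{ai}\cdot w_i\quad\text{and}\quad f_a:=s_a/s_0,
  \qquad\text{for }0\le a\le n+1 .
\]
These forms define a generic projection of the birational image of $X$. So
$f_1,\dots,f_n$ is a transcendence basis of $\bC(X)$, and
$\bC(X)=\bC(f_1,\dots,f_{n+1})$.

If any form in $R_m$ has a pole along a prime divisor $E$ over $X$, then so does
$s_0$. Indeed, \eqref{eq:ord} gives $A_{X',B'}(E)\le A_{X,\Delta}(E)<1$. By
Fact~\ref{fact:places}, the divisor $E$ is defined over $\kappa$. Since
$R_m\subseteq W_j$, Fact~\ref{fact:min} shows that $\ord_Es_0<0$.

\subsubsection*{Step 3: Derivations that annihilate the forms}

Assume that $\delta\in\Der(\bC)$ satisfies $\nabla_\delta s_a=0$ for all $a$. We
claim that $\delta$ vanishes on $k_X$.

The kernel $k$ of $\delta$ is an algebraically closed subfield of $\bC$. Let
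$\Phi$ be the irreducible polynomial with $\Phi(f_1,\dots,f_{n+1})=0$, scaled so
that one coefficient is $1$. Since $\nabla_\delta f_a=0$ for all $a$, applying
$\delta$ to the coefficients of $\Phi$ gives another relation. This relation
involves a proper subset of the monomials of $\Phi$, and is therefore zero. So
$\Phi$ defines a hypersurface over $k$ that is birational to $X$.

The same argument, applied to a reduced fraction, shows that an element of
$\bC(f_1,\dots,f_n)$ is annihilated by $\nabla_\delta$ only if it lies in
$k(f_1,\dots,f_n)$. Expanding in powers of $f_{n+1}$, we find that the kernel of
$\nabla_\delta$ on $\bC(X)$ is $k(f_1,\dots,f_{n+1})$. This kernel contains
$s_0/(df_1\wedge\dots\wedge df_n)^{\otimes m}$. As a form on the hypersurface,
$s_0$ is thus defined over $k$.

Choose a smooth, dense open subset $U$ of the hypersurface, defined over $k$, on
which $s_0$ is regular. By Step~2, all forms in $R_m$ are regular on $U$.
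Proposition~\ref{prop:descent} gives $k_X\subseteq k$, as claimed.

\subsubsection*{Step 4: End of proof}

Let $T$ be the finite-dimensional complex vector space of derivations
$\kappa\to\bC$. For $\tau\in T$, the form $\nabla_\delta w_i$ is the same for all
extensions $\delta\in\Der(\bC)$ of $\tau$. Denote it by $\nabla_\tau w_i$. It
depends linearly on $\tau$, and lies in $W_{j+1}$ by Lemma~\ref{lem:Lie}. The
subspace
\[
  T':=\Bigl\{\tau\in T\ \Bigm|\
  \sum\nolimits_i\lambda_{ai}\cdot\nabla_\tau w_i\in W_j
  \text{ for all }0\le a\le n+1\Bigr\}
\]
therefore has codimension at most $(n+2)\cdot e$.

Since the $\lambda_{ai}$ are algebraically independent over $\kappa$, any
$\tau\in T'$ extends to a derivation $\delta$ of $\bC$ with arbitrarily
prescribed values $\delta(\lambda_{ai})$. We can choose these values so that
\[
  \nabla_\delta s_a=\sum\nolimits_i\delta(\lambda_{ai})\cdot w_i
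  +\sum\nolimits_i\lambda_{ai}\cdot\nabla_\tau w_i=0\quad\text{for all }a .
\]
By Step~3, the derivation $\tau$ vanishes on $k_X$. On the other hand, $T$
surjects onto the space of derivations $k_X\to\bC$, which has dimension
$\nmod(X,\Delta)$. It follows that $\nmod(X,\Delta)\le(n+2)\cdot e$. Together
with \eqref{eq:pigeon} and the bound $d\le b\cdot n^2\cdot\MY$, this proves
\eqref{eq:explicit}. \qed

\subsection{Proof of Theorem~\ref*{thm:main}}

The divisor $K_X$ is semiample by the Basepoint-Free Theorem,
\cite[Thm.~3.3]{KM98}. Theorem~\ref{thm:pairs} thus applies to $(X,0)$. \qed

\subsection{Proof of Corollary~\ref*{cor:families}}\label{ssec:families}

It suffices to show that $\nmod(X_s)\ge\dim S$ for very general $s$. The family
is defined over a countable, algebraically closed field $k_0$. For very general
$s$, the field $k_0(s)$ has transcendence degree $\dim S$ over $k_0$. Let $k$ be
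the algebraic closure of the compositum of $k_0$ and $k_{X_s}$. Then
$X_{\sigma(s)}\cong X_s$ for every automorphism $\sigma$ of $\bC$ over $k$. By
assumption, the orbit of $s$ under these automorphisms is countable, which forces
$s\in S(k)$. Hence $\dim S\le\operatorname{trdeg}_{k_0}k\le\nmod(X_s)$. \qed

\section{Infinitesimal deformations}\label{sec:inf}

In this section, $\Delta=0$. We keep the notation of
Section~\ref{sec:notation}.

\subsection{Preparation for the proof of Theorem~\ref*{thm:inf}}

The following estimate takes the place of the pigeonhole argument.

\begin{lem}[Adding a divisor]\label{lem:add}
  Let $H$ be a very ample divisor and $D$ an effective Weil divisor on $X$. Then
  \[
    h^0(X,H+D)-h^0(X,H)\le n\cdot\bigl(\vol(2H+D)-\vol(2H)\bigr).
  \]
\end{lem}
\begin{proof}
  We remove one component of $D$ at a time. Let $P\le D$ be a prime divisor and
  set $M:=2H+D$. It suffices to show that
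  \[
    h^0(X,H+D)-h^0(X,H+D-P)\le n\cdot\bigl(\vol(M)-\vol(M-P)\bigr).
  \]
  The left side is the dimension of the restriction of $H^0(X,H+D)$ to the
  generic point of $P$, and we may assume that it is positive. As $H$ is very
  ample, the restriction $V$ of $H^0(X,M)$ is then at least as large, and maps
  $P$ birationally onto a variety of some degree $e\ge1$. In particular,
  $\dim V\le e+n-1\le n\cdot e$.

  Consider the Newton-Okounkov body $\Gamma(M)\subset\mathbb R^n_{\ge0}$ for a
  flag that starts with $P$ and is centred at a general point of $P$,
  \cite{LM09,KK12}. It is convex, of Euclidean volume $\vol(M)/n!$. Its
  intersection with $\{x_1\ge1\}$ contains a translate of the non-empty body
  $\Gamma(M-P)$. Its intersection with $\{x_1=0\}$ contains the body of the
  algebra generated by $V$, whose $(n-1)$-dimensional volume is $e/(n-1)!$. By
  convexity, $\Gamma(M)\cap\{x_1\le1\}$ contains a cone of height one over that
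  body. This gives $\vol(M)-\vol(M-P)\ge e$.
\end{proof}

\subsection{Proof of Theorem~\ref*{thm:inf}}

\subsubsection*{Step 1: Setup}

By effective basepoint freeness \cite{Kol93}, there exists a number $a\ge2$,
depending only on $n$ and $r$, such that $H:=aK_X$ is very ample. Since $\sT_X$
is reflexive, removing a subset of codimension at least two from $U$ induces an
injection on $H^1(U,\sT_X)$. We may thus assume that $U=X^\circ$. As $X$ is
Cohen-Macaulay, Kawamata-Viehweg vanishing gives
\begin{equation}\label{eq:van}
  H^1(U,\sO_X(H))=H^1(X,\sO_X(H))=0 .
\end{equation}
Let $N\subseteq H^1(U,\sT_X)$ be any finite-dimensional subspace. Choose an
affine cover $(U_\alpha)$ of $U$, and represent the classes $\eta\in N$ by
cocycles $(\xi_{\alpha\beta})$ that depend linearly on $\eta$. We denote Lie
derivatives by $\mathcal L$.

\subsubsection*{Step 2: Rational trivialisation}

We claim that there exist an effective Weil divisor $D$ of degree
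\[
  d\le(2na+1)\cdot\min\{v,\ n^2\cdot\MY\}
\]
and rational vector fields $\xi_\alpha$ that depend linearly on $\eta$, have
poles bounded by $D$ on $U_\alpha$, and satisfy
$\xi_{\alpha\beta}=\xi_\alpha-\xi_\beta$.

Assume first that $\MY<v/n^2$. The cocycles pull back to $\what X^\circ$ and
define an extension \eqref{eq:ext} of $\what\Omega$ by $N^*\otimes\sO$, together
with a $G$-invariant splitting over each $U_\alpha$. The differences between
these and the rational splitting of Proposition~\ref{prop:split} descend to the
desired vector fields, with $D=\lfloor D_0\rfloor$.

If $\MY\ge v/n^2$, choose general sections $s_0,\dots,s_n\in H^0(X,H)$. By
\eqref{eq:van}, we can write
$\mathcal L_{\xi_{\alpha\beta}}s_i=t_{i\alpha}-t_{i\beta}$, with
$t_{i\alpha}\in H^0(U_\alpha,H)$ depending linearly on $\eta$. Define
$\xi_\alpha$ by the equations
\[
  (s_0\,ds_i-s_i\,ds_0)(\xi_\alpha)=s_0t_{i\alpha}-s_it_{0\alpha},
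  \qquad1\le i\le n .
\]
By Cramer's rule, its poles are bounded by the divisor $D\in|K_X+2nH|$ of
$\bigwedge_i(s_0\,ds_i-s_i\,ds_0)$. This proves the claim.

\subsubsection*{Step 3: End of proof}

Choose new sections $s_0,\dots,s_n\in H^0(X,H)$ such that, at the generic point
of every component of $D$, the section $s_0$ does not vanish and the $s_i/s_0$
are \'etale coordinates. The forms
$\mathcal L_{\xi_\alpha}s_i\in H^0(U_\alpha,H+2D)$ differ on overlaps by sections
of $\sO_X(H)$. By \eqref{eq:van}, their common polar part is that of a section
over $U$, which extends to $X$. We obtain a linear map
\[
  N\to\bigl(H^0(X,H+2D)/H^0(X,H)\bigr)^{\oplus(n+1)}.
\]
If $\eta$ lies in its kernel, then the functions $\xi_\alpha(s_i/s_0)$ are
regular at the generic points of $D\cap U_\alpha$. So $\xi_\alpha$ is regular on
$U_\alpha$, and $\eta=0$. Lemmas~\ref{lem:add} and \ref{lem:h0} now give
\begin{align*}
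  \dim N&\le n(n+1)\cdot\bigl((2a+2d/v)^n-(2a)^n\bigr)\cdot v\\
  &\le2n^2(n+1)\cdot(2a+2d/v)^{n-1}\cdot d .
\end{align*}
Since $d/v\le2na+1$ and $d\le(2na+1)\cdot n^2\cdot\MY$, the theorem follows. \qed

\subsection{Proof of Theorem~\ref*{thm:surfaces}}

\subsubsection*{Step 1: Setup}

Here $v=c_1^2$ and $\MY=6c_2-2c_1^2$, so the assumption says that $\MY<v/4$. Set
$t:=h^1(X,\sT_X)$ and consider the universal extension
\[
  0\to\sO_X^{\oplus t}\to\sE\to\Omega^1_X\to0 .
\]
Let $\sF\subseteq\sE$ be the rational splitting of Proposition~\ref{prop:split}.
It is reflexive, hence locally free. Its divisor $D$ has degree $d\le\MY<v/4$.
With $\sQ:=\sE/\sF$, Remark~\ref{rem:smooth} and \eqref{eq:MY} give
\begin{equation}\label{eq:surf}
  \MY\ge2d-D^2-6\ch_2(\sQ)\ge\tfrac74\cdot d-6\ch_2(\sQ),
\end{equation}
where the second inequality uses that $D^2\le d^2/v$.

Set $\sS:=\Omega^1_X/\sF=\sQ/\sO_X^{\oplus t}$, and write
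$\sS^\vee:=\sE xt^1(\sS,\sO_X)=\sF^*/\sT_X$. Since the universal extension splits
over $\sF$, the map $H^1(X,\sT_X)\to H^1(X,\sF^*)$ is zero. Therefore,
$t\le h^0(X,\sS^\vee)$.

\subsubsection*{Step 2: Counting sections}

Filter $\sQ$ by the saturations of the subsheaves
$\sO_X^{\oplus i}\subseteq\sO_X^{\oplus t}$. The successive quotients are torsion
free of rank one and come with a non-zero section. They thus have the form
$\mathscr I_{Z_i}(C_i)$, where $C_i\ge0$ is the divisor of the section and $Z_i$
is a finite scheme, of length $z_i$. We have
\[
  D=\sum C_i\quad\text{and}\quad\ch_2(\sQ)=\sum\bigl(\tfrac12C_i^2-z_i\bigr).
\]
The induced filtration of $\sS$ has quotients $\mathscr I_{Z_i}(C_i)/\sO_X$,
which are subsheaves of colength $z_i$ in $\sO_{C_i}(C_i)$. Dually, $\sS^\vee$
has a filtration whose quotients contain $\sO_{C_i}$ with colength $z_i$. Hence
$t\le\sum\bigl(h^0(\sO_{C_i})+z_i\bigr)$.

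Next, we use a classical argument of Ramanujam. If $C$ is an effective divisor
with $h^0(\sO_C)>1$, then some non-zero section of $\sO_C$ vanishes on a
component. Let $C'$ be the largest subdivisor on which it vanishes, and set
$C'':=C-C'$. The section gives an injection $\sO_{C''}\to\sO_{C''}(-C')$, whose
cokernel has length $-C'\cdot C''\ge0$. It follows that
\[
  h^0(\sO_C)\le h^0(\sO_{C'})+h^0(\sO_{C''})-C'\cdot C'' .
\]
Splitting the $C_i$ in this way for as long as possible, we arrive at a
decomposition $D=A_1+\dots+A_p$ into non-zero effective divisors and at an
integer $z\ge0$, such that
\[
  t\le p+z\quad\text{and}\quad\ch_2(\sQ)=\tfrac12\sum A_i^2-z .
\]

\subsubsection*{Step 3: End of proof}

Write $x_i:=K_X\cdot A_i$ and $y_i:=A_i^2$. By \eqref{eq:surf},
\[
  \MY\ge\sum\bigl(\tfrac74\cdot x_i-3y_i\bigr)+6z .
\]
The integers $x_i$ and $y_i$ have the same parity, and $0\le x_i\le d<v/4$. The
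Hodge index theorem therefore gives $y_i<x_i/4$. If $x_i=0$, then $y_i\le-2$. If
$x_i=1$, then $y_i\le-1$. If $x_i\in\{2,3\}$, then $y_i\le0$. If $x_i\ge4$, then
$\frac74x_i-3y_i>x_i\ge4$. In every case, $\frac74x_i-3y_i\ge\frac72$. So
$2\cdot(3c_2-c_1^2)=\MY\ge\frac72\cdot(p+z)\ge\frac72\cdot t$. \qed

\section{Examples and further directions}\label{sec:examples}

\subsection{Optimality of the linear order}

\begin{example}[Products]
  Fix a projective manifold $F$ of dimension $n-1$ with ample canonical divisor,
  and let $X:=C\times F$, where $C$ is a very general curve of genus $g\ge2$.
  Then $\MY(X)$ is a fixed multiple of $g-1$, and $h^1(X,\sT_X)\ge3g-3$. A
  projective manifold has only finitely many fibrations over curves of genus at
  least two, so Section~\ref{ssec:families} shows that $\nmod(X)\ge3g-3$ as well.
  In no dimension can the lower bounds of Theorems~\ref{thm:main} and
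  \ref{thm:inf} be replaced by functions of faster growth.
\end{example}

For surfaces, the linear order remains optimal arbitrarily close to the
Miyaoka-Yau line. The following construction is due to Sommese \cite{Som84}.

\begin{example}[Surfaces close to ball quotients]
  There exists a smooth compact ball quotient surface that is fibred over a curve
  of genus at least two. Let $g$ be the genus of the fibres, and let $S_e$ be
  obtained by an \'etale base change of degree $e$. Take a double cover of the
  new base, branched at $2r$ very general points, and let $X\to S_e$ be the
  induced double cover. Then $K_X$ is ample, and
  \[
    c_1^2(X)=2e\cdot c_1^2(S_1)+8r(g-1),\qquad\MY(X)=8r(g-1).
  \]
  By the theorem of Kobayashi and Ochiai, there are only finitely many
  surjections $X\to S_e$. So $X$ determines the branch points up to finitely many
  choices, and $\nmod(X)\ge2r$. Here $e$ and $r$ are arbitrary.
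\end{example}

\subsection{The constants}

Inequality~\eqref{eq:explicit} is explicit in terms of the number $\ell$ of
Fact~\ref{fact:HMX}, but is certainly far from sharp. The product of two curves
of genus two has six moduli and satisfies $\MY=8$, so that
$\varepsilon_2\le\frac43$. We do not know whether $\frac43$ is the optimal
constant for smooth surfaces.

\subsection{Dependence on the index}

We do not know whether the constant in Theorem~\ref{thm:inf} can be chosen
independently of $r$. The proof of Theorem~\ref{thm:main} avoids the index by
means of Proposition~\ref{prop:descent}, which is a statement about fields. We
have no analogue of it for first-order deformations.

\end{document}
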